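\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bP{{\mathbb P}}
\def\bG{{\mathbb G}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fg{{\mathfrak g}}
\def\bp{{\mathbf p}}
\def\eps{\varepsilon}
\def\Log{{\rm Log}}
\def\Mat{{\rm Mat}}
\def\GL{{\rm GL}}
\def\Hom{{\rm Hom}}

\title{Logarithmic motives and canonical forms beyond polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the differential equations of any family of dimensionally
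regularized Feynman integrals, described by twisted cohomology, can be
brought to $\eps$-factorized form by a change of basis that is rational
in $\eps$. No assumption is made on the underlying geometry. This
answers a question of Henn. We regard dimensional regularization as a
twist by the logarithmic motive, and we show that the resulting Hodge
filtration always provides a rational basis of master integrals whose
connection matrix is a Laurent polynomial in $\eps$, of the shape
observed by the $\eps$-collaboration. A Birkhoff factorization then gives
the $\eps$-form. Using limiting mixed Hodge structures, we choose it to
have logarithmic poles with constant residues at a prescribed boundary
point, and letters that are independent modulo total derivatives. We
compute the number of new transcendental functions in this basis and
show that its intersection matrix is constant up to a power of $\eps$.
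\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The objects studied in this paper are families of Feynman integrals in
$D=D_0-2\eps$ dimensions, with $D_0$ an integer. Integration by parts
reduces such a family to a finite vector $I$ of master integrals, which
satisfies
\begin{equation}\label{DE}
dI=A(x,\eps)\,I .
\end{equation}
Here $A$ is a matrix of one-forms in the kinematic variables $x$,
rational in $x$ and $\eps$. Henn \cite{Henn} conjectured that in a
suitable basis the system becomes
\begin{equation}\label{epsform}
dJ=\eps\,B(x)\,J ,
\end{equation}
and asked for a proof or disproof of the existence of such a basis; see
also \cite{ABD}. A system of the form \eqref{epsform} is solved to all
orders in $\eps$ by iterated integrals of the entries of $B$, called the
letters. The change of basis may be transcendental in $x$. It must be
rational in $\eps$, since otherwise a fundamental solution would
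trivialize \eqref{DE}.

\smallskip

For polylogarithmic integrals there are reduction algorithms and a
criterion for their success \cite{Lee}, \cite{LP2}. Beyond that class,
the form \eqref{epsform} has been constructed for many families
attached to elliptic curves, curves of higher genus, and Calabi--Yau
varieties \cite{AW}, \cite{PWW}, \cite{GNTW}, \cite{DPS}, \cite{DMN},
\cite{FMN}. The most general result is due to the $\eps$-collaboration
\cite{Bree1}, \cite{Bree2}. They prove that \eqref{epsform} can be
reached if one already has a basis in which $A$ is a Laurent polynomial
in $\eps$ compatible with a filtration. Their reduction algorithm has
produced such a basis, on the maximal cut, in every example tested, but
its existence in general was left as a conjecture.

\smallskip

Our aim is to prove the existence of both normal forms, for arbitrary
geometry and any number of loops and scales, on or off the maximal cut.

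\smallskip

The method comes from Marcolli's work \cite{Mar} on renormalization.
There, dimensional regularization is interpreted as the product of the
motive of a graph with the logarithmic pro-motive, pulled back along the
graph polynomial, and the regularized integrals are related to limiting
mixed Hodge structures. We apply this interpretation over the space of
kinematic variables. It makes $\eps$ an operator of Hodge type $(-1,-1)$
on a tower of variations of mixed Hodge structure. The tower only sees
formal power series in $\eps$. However, each step of its Hodge filtration
consists of classes that are {\em polynomial} in $\eps$, and this is what
allows us to return to \eqref{DE}. Griffiths transversality then says
exactly that a basis adapted to the Hodge filtration has the Laurent
polynomial form of \cite{Bree1} (Theorem \ref{rational}).

\smallskip

We pass from this form to \eqref{epsform} by a Birkhoff factorization
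in $\eps$, the operation that performs minimal subtraction in
\cite{CK} and \cite{Mar}. In our case it reduces to a finite system of
linear equations. It gives a closed version of the second step of
\cite{Bree1}, which also works at singular points. The outcome is a
positive answer to Henn's question, which remains valid after imposing
any additional relations among the integrals (Theorem \ref{henn}).

\smallskip

In current usage a {\em canonical} basis satisfies more than
\eqref{epsform}. The letters should have logarithmic poles at the point
of expansion, and they should be independent modulo total derivatives
\cite{DPSS}, \cite{DMP}. We prove that both conditions can be met, by
normalizing the factorization with Deligne's splitting of the limiting
mixed Hodge structure (Theorem \ref{canonical}). The same theorem
computes the transcendence degree of the field of functions that enter
the change of basis. We also show that the intersection matrix of this
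basis is a constant matrix times a power of $\eps$
(Corollary \ref{intersection}). Independence of the kinematics was
proved in \cite{DPSS} assuming a canonical basis, and the monomial
dependence on $\eps$ was found for the bases studied in \cite{Bree3}.

\smallskip

Several of the tools have a history in other settings. Splittings of
mixed Hodge structures were used by M.~Saito \cite{Sa1} to construct
good bases of Brieskorn lattices, and by Deligne \cite{De4} at points of
maximal degeneration. Birkhoff factorization normalizes the quantum
differential equation in \cite{Guest}. Hodge structures on completed
Alexander modules go back to Hain \cite{Hain}, and the Taylor
coefficients of Lauricella integrals were treated motivically by Brown
and Dupont \cite{BD}.

\smallskip

Our results are existence theorems. In particular, we do not prove that
the specific ordering proposed in \cite{Bree1} for the Laporta algorithm
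always finds a basis of the required kind.

\section{Feynman integrals and twisted cohomology}\label{TwistSec}

This section fixes the class of differential systems that we work with
and the two normal forms that we want to reach.

\subsection{Twisted families}

Let $S$ be a smooth irreducible complex variety, the space of kinematic
variables, and let $K=\C(S)$. By a {\em system} we mean a finite
dimensional $K(\eps)$-vector space $M$ with an integrable connection
$\nabla$ along $S$, for which $\eps$ is a constant. A basis, written as
a column $I=(I_1,\ldots,I_r)$, has a connection matrix $A$ defined by
$\nabla I=AI$.

\begin{defn}
A twisted family $(U,\Lambda,f)$ consists of a smooth quasi-projective
variety $U$ over $K$ of pure dimension $n$, a simple normal crossings
divisor $\Lambda\subset U$, possibly empty, and an invertible function
$f$ on $U$.
\end{defn}

Choose a smooth projective compactification $X$ of $U$ such that
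$E=X\smallsetminus U$ and the closure of $\Lambda$, still written
$\Lambda$, together form a simple normal crossings divisor. Put
\begin{equation}\label{complex}
\Omega^a=\Omega^a_{X/K}(\log(E+\Lambda))(-\Lambda),\qquad
C=\Big(\Omega^\bullet[\eps],\ d+\eps\,\frac{df}{f}\wedge\Big).
\end{equation}
The hypercohomology groups $H^i(X,C)$ are finitely generated
$K[\eps]$-modules with a Gauss--Manin connection. The system of the
family is
\begin{equation}
M(U,\Lambda,f)=H^n(X,C)\otimes_{K[\eps]}K(\eps).
\end{equation}
The residues of $\eps\,df/f$ are integer multiples of $\eps$. Hence,
after localizing $K[\eps]$ at the origin, the cohomology is unchanged if
one allows poles of any order along $E$ (\cite{De1}, II.3). It is then
the twisted algebraic de Rham cohomology of $(U,\Lambda)$, and does not
depend on $X$. A morphism $\varphi:U'\to U$ with
$\varphi(\Lambda')\subset\Lambda$ and $f\circ\varphi=f'$ induces a
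pullback $\varphi^*$ on it. For $U$ affine and $\Lambda$ empty,
$M(U,\Lambda,f)$ is the space of integrands $f^\eps\omega$ modulo
integration by parts.

\subsection{Sectors, cuts, and symmetries}

A {\em geometric map} is a map between finite direct sums of systems
$M(U,\Lambda,f)$, all with the same $n$, whose components are
$\Q$-linear combinations of pullbacks.

\begin{defn}\label{geometric}
A system is geometric if it is the image of $\alpha$ in the cokernel of
$\alpha'$, for two geometric maps $\alpha$, $\alpha'$ with the same
target.
\end{defn}

Let us recall how Feynman integrals give such systems. In the Baikov
representation \cite{Bai}, an $\ell$-loop integral with $m$ propagators
and $e$ independent external momenta is, up to a factor depending only
on $\eps$,
\begin{equation}\label{baikov}
\int \cG^{(e+1-D)/2}\,\cB(z)^{(D-\ell-e-1)/2}\,
\frac{dz_1\cdots dz_n}{z_1^{\nu_1}\cdots z_n^{\nu_n}} .
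\end{equation}
Here $\cG\in K^*$ and $\cB\in K[z]$ are Gram determinants, and the
$\nu_i$ are integers with $\nu_i\leq0$ for $i>m$. Take
$\Lambda=\emptyset$, $f=\cG/\cB$ and
$$ U=\{(z,y)\,:\ \cB\,z_1\cdots z_m\neq0,\ \
y^2=\cG^{e+1-D_0}\cB^{D_0-\ell-e-1}\}. $$
The integrands lie in the odd part of $M(U,\emptyset,f)$, which is the
image of $1-\iota^*$ for the involution $\iota:y\mapsto-y$. A subsector
is the image of the restriction map from the larger variety on which
some of the $z_i$ are allowed to vanish. Symmetry relations coming from
changes of variables are differences of pullbacks. Thus sectors, taken
modulo subsectors or modulo such symmetries, are geometric systems. So
are the twisted cohomologies of cuts, those of loop-by-loop
representations (after rescaling $\eps$), and those of the parametric
representation \cite{LP1}, where $\Lambda$ is the union of the
coordinate hyperplanes.

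As in \cite{MM}, \cite{Bree1} and \cite{DPSS}, we take twisted
cohomology as the meaning of reduction by integration by parts. One may
wish to keep only a subfamily closed under differentiation, or to
impose all the linear relations that hold after integration over a
particular contour. The result is a subquotient of a geometric system,
and we treat arbitrary subquotients as well.

\subsection{Normal forms}

\begin{defn}\label{filtered}
A basis $I$ of a system is filtered, with levels
$p_1,\ldots,p_r\in\Z$, if
\begin{equation}\label{laurent}
A_{ij}=\sum_{k=p_i-p_j}^{1}\eps^kA^{(k)}_{ij},\qquad
A^{(k)}_{ij}\in\Omega^1_{K/\C},
\end{equation}
where an empty sum is zero.
\end{defn}

With $|\mu|_i=n-p_i$, this is condition (23) of \cite{Bree1}. We write
$\eps^{\bp}$ for the diagonal matrix with entries $\eps^{p_i}$, and we
set
\begin{equation}\label{tilde}
e=\eps^{-\bp}I,\qquad \tilde A=\eps^{-\bp}A\,\eps^{\bp},\qquad
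w=\max_ip_i-\min_ip_i .
\end{equation}
Then $\nabla e=\tilde Ae$, and \eqref{laurent} says that $\tilde A_{ij}$
is a polynomial in $\eps$ of degree at most $p_j-p_i+1$.

\smallskip

Let $\bar S$ be a smooth variety containing $S$ as the complement of a
simple normal crossings divisor, and let $o\in\bar S$. Choose algebraic
local coordinates centered at $o$ in which the boundary is
$x_1\cdots x_s=0$. The case $s=0$ of an interior point is allowed. Let
$\cO_o$ be the ring of holomorphic germs at $o$. Given a basis $I$ of
$M$ and $g\in\GL_r(\cO_o[\eps^{-1}])$, put $J=gI$, and let $K_J$ be the
field generated over $K$ by the coefficients of the entries of $g$.

\begin{defn}\label{candef}
The basis $J$ is canonical at $o$ if the following hold.
\begin{enumerate}
\item[(i)] The field $K_J$ is closed under differentiation, and
$\nabla J=\eps BJ$, where the entries of $B$ are one-forms with
coefficients in $K_J$.
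\item[(ii)] One has $B=\sum_{j=1}^sR_j\,dx_j/x_j+d\Phi_1$, where the
matrices $R_j$ are constant and $\Phi_1$ is holomorphic at $o$.
\item[(iii)] If a $\C$-linear combination of the entries of $B$ has a
primitive that is algebraic over $K_J$, then this combination is zero.
\end{enumerate}
\end{defn}

\section{Logarithmic motives and the Hodge filtration}\label{HodgeSec}

In this section we put a Hodge structure on the $\eps$-expansion of a
geometric system and use it to construct a filtered basis.

\subsection{Variations of mixed Hodge structure}\label{FactsSec}

By a {\em variation} we mean an admissible, graded polarizable variation
of mixed $\Q$-Hodge structure on $S$, whose weight graded local systems
admit $\Z$-lattices. We use the same letter for a variation and for the
generic fiber of its algebraic de Rham bundle. Tate twists satisfy
$F^p(Q(1))=F^{p+1}Q$. We need the following known results.

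\smallskip

(H1) Variations form an abelian category with tensor products and duals.
Morphisms are strict for $F$. The connection is regular singular, has
quasi-unipotent local monodromies, and satisfies
$\nabla F^p\subset F^{p-1}\otimes\Omega^1_{K/\C}$ (\cite{De2}, \cite{SZ},
\cite{Kas}).

\smallskip

(H2) Suppose that the local monodromies of $Q$ at $o\in\bar S$ are
unipotent. Let $\bar Q$ be Deligne's extension near $o$, with logarithmic
poles and nilpotent residues. The $F^p$ extend to algebraic subbundles of
$\bar Q$, and induce on the fiber $V$ at $o$ the Hodge filtration of the
limiting mixed Hodge structure. This structure is an exact tensor functor
of $Q$, and the residues act on it with type $(-1,-1)$ (\cite{Kas}).
Deligne's splitting $I^{p,q}$ gives a grading
\begin{equation}\label{grading}
V=\bigoplus_pV^p,\qquad V^p=\bigoplus_qI^{p,q},\qquad
F^pV=\bigoplus_{p'\geq p}V^{p'},
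\end{equation}
which is compatible with morphisms, tensor products and duals. The
residues have degree $-1$ for this grading.

\smallskip

(H3) The monodromy invariants of a variation form a subvariation, on
which $F$ is constant (\cite{SZ}, \cite{Sa2}, \cite{And}). If $G$ is the
Zariski closure of the monodromy group, its identity component $G^\circ$
has no nontrivial characters. Indeed, $G^\circ$ acts on the weight graded
variation through a semisimple group (\cite{De2}, 4.2.9), and the kernel
of this action is unipotent.

\smallskip

(H4) Suppose that $X\to S$ is smooth and projective, with $E+\Lambda$ a
relative simple normal crossings divisor. Let $Q$ be a variation on
$U=X\smallsetminus E$ that has an integral structure and unipotent
monodromy along $E$. Then the fiberwise cohomology $H^i(U,\Lambda;Q)$ is
a variation on $S$, functorially in the pair and in $Q$. Its de Rham
bundle is the relative hypercohomology of $\Omega^\bullet\otimes\bar Q$,
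and $F^p$ is the image of the hypercohomology of the subcomplex with
terms $\Omega^a\otimes F^{p-a}\bar Q$. For $\Lambda=\emptyset$ see
\cite{Sa2}, 3.11 and 3.27. The general case follows by resolving along
the strata of $\Lambda$.

\subsection{The logarithmic variation}

Let $(U,\Lambda,f)$ be a twisted family. We shrink $S$ once and for all,
so that the finitely many families and morphisms under consideration
extend over $S$ as in (H4).

The Hodge realization of the logarithmic motive is a symmetric power of
the Kummer variation on $\bG_m$ (\cite{BeDe}; \cite{Mar}, \S6). We denote
by $\Log_k$ the pullback along $f$ of the one of rank $k$. Explicitly,
\begin{equation}\label{log}
\Log_k=\cO_U[\eps]/(\eps^k),\qquad \nabla=d+\eps\,\frac{df}{f},\qquad
F^p=\bigoplus_{0\leq j\leq-p}\cO_U\,\eps^j .
\end{equation}
The weight filtration is $W_{-2j}=W_{-2j+1}=(\eps^j)$, and the rational
structure is spanned by the sections $(2\pi i\eps)^jf^{-\eps}$. Deligne's
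extension to $X$ is $\cO_X[\eps]/(\eps^k)$, with the same formula for
$F$. Reduction $\Log_{k+1}\to\Log_k$ and multiplication
$\eps:\Log_k(1)\to\Log_{k+1}$ are morphisms of variations.

\begin{defn}\label{tower}
A Hodge tower is a finitely generated $K[[\eps]]$-module $P$ with a
connection along $S$, together with a structure of variation on each
$P_k=P/\eps^kP$, such that $P_{k+1}\to P_k$ and $\eps:P_k(1)\to P_{k+1}$
are morphisms. We put $F^pP=\varprojlim_kF^pP_k$. A morphism of towers is
a $K[[\eps]]$-linear map inducing morphisms of variations.

A Hodge lattice in a system $M$ is a $\nabla$-stable $K[[\eps]]$-lattice
$L\subset M\otimes_{K(\eps)}K((\eps))$ with a structure of Hodge tower,
such that $F^pL\subset M$ for all $p$.
\end{defn}

\begin{lem}\label{quotient}
Let $P$ be a Hodge tower. Let $N\subset P$ be its torsion submodule, or
the image or the kernel of a morphism of towers. Then $P/N$ is a Hodge
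tower, and $F^pP\to F^p(P/N)$ is surjective.
\end{lem}

\proof We show that the image $N_k$ of $N$ in $P_k$ is a subvariation.
This is clear if $N$ is the image of a morphism. If $N$ is the torsion
submodule and $\eps^cN=0$, then $N_k$ is the kernel of
$\eps^c:P_k(c)\to P_{k+c}$. If $N$ is the kernel of $\varphi:P\to P'$,
the Artin--Rees lemma gives $c$ with
$\eps^{k+c}P'\cap\varphi(P)\subset\eps^k\varphi(P)$ for all $k$. Then
$N_k$ is the image in $P_k$ of the kernel of $P_{k+c}\to P'_{k+c}$.

Thus $(P/N)_k=P_k/N_k$ is a variation. The maps $F^pP_k\to F^p(P/N)_k$
are surjections of finite dimensional spaces, so they remain surjective
in the limit.
\endproof

\begin{prop}\label{lattice}
Every geometric system has a Hodge lattice $L$ with $F^0L_1=L_1$ and
$F^{n+1}L_1=0$.
\end{prop}

\proof Consider first a twisted family, and put $H=H^n(X,C)$ and
$P=H\otimes_{K[\eps]}K[[\eps]]$. By (H4) and \eqref{log}, the space
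$H_k=H^n(X,C/\eps^kC)$ is the variation $H^n(U,\Lambda;\Log_k)$. There
are exact sequences
$$ 0\to P_k\to H_k\to\ker\big(\eps^k\,|\,H^{n+1}(X,C)\big)\to0 . $$
The reduction $H_{k+c}\to H_k$ induces multiplication by $\eps^c$ on the
terms on the right. For large $c$ this is zero, so the image of the
reduction is $P_k$. Hence $P_k$ is a subvariation of $H_k$, and $P$ is a
Hodge tower. Geometric maps induce morphisms of these towers.

Now let $F^pC\subset C$ be the subcomplex with terms
\begin{equation}\label{FC}
\bigoplus_{0\leq j\leq a-p}\Omega^a\,\eps^j .
\end{equation}
Its terms are coherent, so $H^n(X,F^pC)$ is finite dimensional over $K$.
Since $a\leq n$, for $k>n-p$ the complex $F^pC$ maps isomorphically onto
the subcomplex of $C/\eps^kC$ that defines $F^pH_k$. For these $k$, the
space $F^pH_k=F^pP_k$ is therefore the image of $H^n(X,F^pC)$. In the
limit, $F^pP$ is the image of
$$ H^n(X,F^pC)\to H\to P . $$
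In particular, every element of $F^pP$ comes from $H$, without
completion.

Let $M$ be given by $\alpha$ and $\alpha'$ as in
Definition \ref{geometric}, and let $P$ now be the tower of the source of
$\alpha$. By Lemma \ref{quotient}, the cokernel of $\alpha'$ on towers is
a tower. Divide $P$ by the kernel of the map to this cokernel, and then
by torsion. The result $L$ is a lattice in $M\otimes K((\eps))$. By the
same lemma it is a Hodge tower and $F^pL$ is the image of $F^pP$, so
$F^pL\subset M$. Finally, $L_1$ is a subquotient of a sum of variations
$H^n(U,\Lambda;\Q)$, which satisfy the stated bounds on $F$.
\endproof

\subsection{The Laurent polynomial form}

\begin{lem}\label{adapted}
Let $L$ be a Hodge lattice in $M$. Let $\bar e_i\in F^{p_i}L_1$ be a
basis of $L_1$ such that each $F^pL_1$ is spanned by the $\bar e_i$ with
$p_i\geq p$. Then the $\bar e_i$ lift to elements $e_i\in F^{p_i}L$. For
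any such lifts,
\begin{equation}\label{FL}
F^pL=\bigoplus_i\ \bigoplus_{0\leq m\leq p_i-p}K\,\eps^me_i ,
\end{equation}
and $I_i=\eps^{p_i}e_i$ is a filtered basis of $M$ with levels $p_i$.
\end{lem}

\proof By strictness the maps $F^pL_{k+1}\to F^pL_k$ are surjective, so
lifts exist. They form a $K[[\eps]]$-basis of $L$. Since they lie in $M$,
they also form a $K(\eps)$-basis of $M$.

As $L$ is free, the sequences
\begin{equation}\label{ext}
0\to L_k(1)\stackrel{\eps}{\to}L_{k+1}\to L_1\to0
\end{equation}
are exact. Strictness gives $F^pL\cap\eps L=\eps F^{p+1}L$, and
$F^pL=0$ for $p>\max p_i$. An element of $F^pL$ becomes divisible by
$\eps$ after subtracting a $K$-linear combination of the $e_i$ with
$p_i\geq p$. This proves \eqref{FL} by descending induction on $p$.

Griffiths transversality holds in each $L_k$, so
$\nabla e_i\in F^{p_i-1}L\otimes\Omega^1_{K/\C}$. By \eqref{FL}, the
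coefficient of $e_j$ in $\nabla e_i$ is a polynomial in $\eps$ of degree
at most $p_j-p_i+1$. This is \eqref{laurent}.
\endproof

\begin{thm}\label{rational}
Every geometric system has a filtered basis with levels
$0\leq p_i\leq n$, in which the number of elements of level $p$ is the
Hodge number $\dim F^pL_1/F^{p+1}L_1$. Every subquotient of a geometric
system also has a filtered basis.
\end{thm}

\proof The first statement follows from Proposition \ref{lattice} and
Lemma \ref{adapted}.

For the second, let $\bP^1$ be the projective line over $K$ with
coordinate $\eps$. A filtered basis of $M$ defines a vector bundle
${\mathcal E}=\bigoplus_i\cO(p_i\cdot\infty)\,e_i$ with generic fiber
$M$. It has the frame $e$ on the affine line and the frame $I$ near
$\infty$. Condition \eqref{laurent} is equivalent to
\begin{equation}\label{bundle}
\nabla_v\,{\mathcal E}\subset{\mathcal E}(\infty)
\end{equation}
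for every derivation $v$ of $K$ over $\C$. If $M'\subset M$ is a
subsystem, then ${\mathcal E}'={\mathcal E}\cap M'$ and
${\mathcal E}/{\mathcal E}'$ are vector bundles with generic fibers $M'$
and $M/M'$, and both satisfy \eqref{bundle}. By the
Birkhoff--Grothendieck theorem, which holds over any field \cite{HM},
each is a direct sum of bundles $\cO(p'_i\cdot\infty)\,e'_i$. Hence $M'$
and $M/M'$ have filtered bases.
\endproof

\begin{rem}{\rm
If $S$, the families and the maps are defined over a subfield of $\C$,
for instance over $\Q$, then so are $L$ and $F^pL$, by \eqref{FC}. The
filtered basis can then be chosen over the same field.}
\end{rem}

\section{Birkhoff factorization and the $\eps$-form}\label{BirkSec}

We now remove the terms of \eqref{laurent} of degree at most zero in
$\eps$. We first do this under a hypothesis on the residues, which is
empty at a regular point. We then show that the hypothesis can be met at
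boundary points.

\subsection{Minimal subtraction}

Fix levels $p_1,\ldots,p_r$ and consider the algebras
\begin{equation}
\fb=\eps^{\bp}\,\Mat_r(\C[[\eps]])\,\eps^{-\bp},\qquad
\fa=\fb\cap\Mat_r(\C[\eps^{-1}]).
\end{equation}
The $(i,j)$ entry of an element of $\fa$ involves only the powers
$\eps^k$ with $p_i-p_j\leq k\leq0$. Thus $\fa$ is a finite dimensional
algebra with unit. Let $T:\fb\to\fa$ be the projection that discards the
positive powers of $\eps$. For $Y\in\fb$, the equation $T(Y)=1$ means
$Y=1+O(\eps)$.

\begin{prop}\label{birkhoff}
Let $I$ be a filtered basis of a system. Suppose that near $o$ the matrix
$A$ has at most logarithmic poles along $x_1\cdots x_s=0$, and that its
residues take at $o$ the values $\eps R_1,\ldots,\eps R_s$, with $R_j$
independent of $\eps$. Then there is a holomorphic germ $g$ with values
in $\fa^\times$ and $g(o)=1$, such that $J=gI$ satisfies {\rm (i)} and
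{\rm (ii)} of Definition \ref{candef}.

Moreover, $dZ=\tilde AZ$ has fundamental matrices $Z$, power series in
$\eps$, such that $Y=\eps^{\bp}Z\eps^{-\bp}$ satisfies
\begin{equation}\label{MS}
T(gY)=1 .
\end{equation}
For any such $Z$, the matrix $g$ is the only solution of the linear
system \eqref{MS} in $\fa$. Its coefficients are rational functions of
the coefficients of $Z$ modulo $\eps^{w+1}$.
\end{prop}

\proof The residues of $\tilde A$ at $o$ are
$N_j=\eps^{-\bp}(\eps R_j)\eps^{\bp}$. They commute, by integrability.
They are nilpotent modulo $\eps$, since their constant terms lower the
level by one.

An integrable logarithmic connection on a polydisk, with nilpotent
residues $N_j$ at the center, has a unique fundamental matrix
$\tilde\Phi\prod_jx_j^{N_j}$ with $\tilde\Phi$ holomorphic on the
polydisk and $\tilde\Phi(o)=1$ (\cite{De1}, II.5). Apply this to
$\tilde A$ modulo $\eps^k$, viewed as a system of rank $rk$. By
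uniqueness, the solutions commute with multiplication by $\eps$ and are
compatible as $k$ varies. Conjugating their limit by $\eps^{\bp}$, we
obtain a fundamental matrix
\begin{equation}\label{frob}
Y=\Phi\,\prod_jx_j^{\eps R_j},\qquad\Phi(x)\in\fb,\qquad\Phi(o)=1,
\end{equation}
of $dY=AY$, where the coefficients of $\Phi$ are holomorphic.

The linear endomorphism $h\mapsto T(h\Phi(x))$ of $\fa$ depends
holomorphically on $x$ and is the identity at $o$. So near $o$ there is a
unique $g(x)\in\fa$ with $T(g\Phi)=1$. It is holomorphic, and it is
invertible in $\fa$ near $o$ because $g(o)=1$. We have obtained a
Birkhoff factorization
\begin{equation}
\Phi=g^{-1}\Phi_+,\qquad\Phi_+=1+\eps\Phi_1+O(\eps^2).
\end{equation}

The connection matrix of $J=gI$ can be computed either from $A$ or from
the fundamental matrix $gY$. This gives
\begin{equation}\label{twoways}
dg\,g^{-1}+gAg^{-1}=d\Phi_+\,\Phi_+^{-1}
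+\eps\sum_j\Phi_+R_j\Phi_+^{-1}\,\frac{dx_j}{x_j}.
\end{equation}
The left side contains only powers $\eps^k$ with $k\leq1$, and the right
side only powers with $k\geq1$. Both sides therefore equal $\eps B$, where
\begin{equation}\label{Bformula}
B=g_0A^{(1)}g_0^{-1}=d\Phi_1+\sum_jR_j\frac{dx_j}{x_j}
\end{equation}
and $g_0$ is the coefficient of $\eps^0$ in $g$. This proves (ii) and
shows that $B$ has coefficients in $K_J$. The identity $dg=\eps Bg-gA$
shows that $K_J$ is closed under differentiation, so (i) holds.

The matrix \eqref{frob} satisfies \eqref{MS}, since
$\prod_jx_j^{\eps R_j}=1+O(\eps)$. Suppose that $Y$ satisfies \eqref{MS}
and that $T(hY)=0$ with $h\in\fa$. Then $hg^{-1}=(hY)(gY)^{-1}$ is both
a polynomial in $\eps^{-1}$ and $O(\eps)$, so $h=0$. This proves
uniqueness. Finally,
\begin{equation}\label{orders}
(hY)_{ij}=\eps^{p_i-p_j}\big(\eps^{-\bp}h\,\eps^{\bp}\,Z\big)_{ij},
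\end{equation}
and $\eps^{-\bp}h\,\eps^{\bp}$ is polynomial in $\eps$. Hence \eqref{MS}
involves only $Z$ modulo $\eps^{w+1}$, and Cramer's rule gives the last
statement.
\endproof

\begin{thm}\label{henn}
Let $M$ be any subquotient of a geometric system. Then $M$ can be brought
to the form $\nabla J=\eps B(x)J$ by a change of basis that is rational
in $\eps$. The change of basis is a matrix over $K(\eps)$ followed by a
matrix $g$ that is polynomial in $\eps^{-1}$, with polynomial inverse.
The coefficients of $g$ are multivalued meromorphic functions on a dense
Zariski open subset of $S$. They are rational functions of finitely many
coefficients in the $\eps$-expansion of a fundamental solution.
\end{thm}

\proof Take a filtered basis, by Theorem \ref{rational}, and apply
Proposition \ref{birkhoff} with $s=0$ at a point where $A$ is regular.
The coefficients of $Z$ continue along every path on which $A$ is
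regular, and $g$ continues meromorphically with them.
\endproof

\subsection{Limiting mixed Hodge structures}\label{LimitSec}

Let $L$ be a Hodge lattice in a system $M$, and let $o\in\bar S$. After
replacing $x_1,\ldots,x_s$ by suitable roots, the local monodromies of
$L_1$ at $o$ are unipotent. By \eqref{ext}, the same is then true for
every $L_k$. From now on we assume that this has been done, and we keep
the notation $S$, $K$ for the resulting cover. Let $V_k$ be the fiber of
$\bar L_k$ at $o$, with the grading \eqref{grading}. Multiplication by
$\eps$ has degree $-1$ on $V_k$.

\begin{lem}\label{residues}
The elements $e_i$ of Lemma \ref{adapted} can be chosen so that, for
every $k$, the $\eps^me_i$ with $0\leq m<k$ form a frame of $\bar L_k$ at
$o$, and $e_i(o)\in V_k^{p_i}$. The corresponding filtered basis
satisfies the hypotheses of Proposition \ref{birkhoff}.
\end{lem}

\proof Choose a homogeneous basis of $V_1$, with degrees $p_i$. Fix
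$k>w$ and lift this basis to vectors $v_i\in V_k^{p_i}$. Extend each
$v_i$ to an algebraic section $e_i$ of the bundle $F^{p_i}\bar L_k$ near
$o$.

For $k'\geq k$, the kernel of $L_{k'}\to L_k$ is an iterated extension of
the $L_1(m)$ with $m\geq k$. For these, $F^{p_i}(L_1(m))=F^{p_i+m}L_1=0$.
By (H2), the map $F^{p_i}\bar L_{k'}\to F^{p_i}\bar L_k$ is thus an
isomorphism near $o$, and it respects the grading of the fibers at $o$.
So $e_i$ lifts uniquely to $F^{p_i}L$, and its image in every
$\bar L_{k'}$ is regular at $o$, with value homogeneous of degree $p_i$.
The images of the $e_i$ in $\bar L_1$ form a frame adapted to $F$. By
\eqref{ext}, the $\eps^me_i$ then form frames of all the $\bar L_{k'}$.

The matrix $\tilde A$ is a polynomial in $\eps$, and modulo $\eps^{k'}$
it is the connection matrix of such a frame. Taking $k'$ large, we see
that it has logarithmic poles. By (H2), each residue sends $e_i(o)$ into
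$V_{k'}^{p_i-1}$. This space is spanned over $\C$ by the vectors
$\eps^{p_j-p_i+1}e_j(o)$ with $p_j-p_i+1\geq0$. In the basis
$I_i=\eps^{p_i}e_i$, the residue at $o$ is therefore $\eps$ times a
constant matrix.
\endproof

We call the basis $J$ obtained from Lemma \ref{residues} and
Proposition \ref{birkhoff} a {\em Hodge basis} of $L$ at $o$. It
satisfies (i) and (ii) of Definition \ref{candef}.

\section{Monodromy, letters, and intersection matrices}\label{MonSec}

It remains to prove that the letters of a Hodge basis are independent.
This follows from the fact that flat Hodge tensors have constant
coordinates in such a basis. The same fact controls sectors and
intersection matrices.

\subsection{Flat Hodge tensors}

Let $J=gI$ be a Hodge basis of $L$ at $o$, and put
$$ u=\eps^{-\bp}J=\tilde g\,e,\qquad
\tilde g=\eps^{-\bp}g\,\eps^{\bp}. $$
The $(i,j)$ entries of $\tilde g$ and $\tilde g^{-1}$ are polynomials in
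$\eps$ of degree at most $p_j-p_i$, and $\tilde g(o)=1$. By \eqref{FL},
the sections $\eps^mu_i$ with $p_i-m\geq p$ span $F^p\bar L_k$. Sending
$\eps^mu_i$ to its value at $o$ gives a holomorphic trivialization of
$\bar L_k$ with fiber $V_k$, in which $F$ is the constant filtration
\eqref{grading}. Moreover,
\begin{equation}\label{beta}
\nabla u_i=\sum_j\eps^{p_j-p_i+1}B_{ij}\,u_j .
\end{equation}
Thus $\nabla=d+\beta$, where $\beta$ is a one-form whose values are
endomorphisms of degree $-1$.

These two properties are preserved by direct sums, tensor products, duals
and Tate twists. Let $Q$ be a variation obtained by these operations from
the $L_k$ of one or more Hodge lattices. We give $\bar Q$ the induced
trivialization, with fiber $V$.

\begin{lem}\label{rigid}
Let $\tau$ be a flat holomorphic section of $F^p\bar Q$ near $o$, with
$\tau(o)\in V^p$. Then $\tau$ is constant in this trivialization, and
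$\beta\tau=0$.
\end{lem}

\proof Write $\tau=\sum_{q\geq p}\tau_q$, where $\tau_q$ takes values in
$V^q$. Flatness means that $d\tau_q=-\beta\tau_{q+1}$ for all $q$. If
$q>p$ and $\tau_{q+1}=0$, then $\tau_q$ is constant and vanishes at $o$,
so it is zero. By descending induction $\tau=\tau_p$. The equations in
degrees $p$ and $p-1$ now read $d\tau=0$ and $\beta\tau=0$.
\endproof

\subsection{Independence of the letters}

Take $k=w+2$ and $V=V_k$. Choose a point $x_*\in S$ close to $o$, and
identify the fiber of $L_k$ at $x_*$ with $V$ by the trivialization
above. Let $G\subset\GL(V)$ be the Zariski closure of the image of
$\pi_1(S,x_*)$, and let $\fg$ be its Lie algebra. We write $F^0\fg$ for
the subalgebra of elements that preserve the Hodge filtration at $x_*$.

\begin{lem}\label{lie}
The Lie algebra $\fg$ is a graded subspace of ${\rm End}(V)$. It contains
$\beta(v)$ for every tangent vector $v$ to $S$ near $o$.
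\end{lem}

\proof By (H3), the group $G^\circ$ has no nontrivial characters.
Chevalley's theorem (\cite{De3}, Proposition 3.1) then gives a finite sum
$\cT(V)$ of spaces $V^{\otimes a}\otimes(V^*)^{\otimes b}$ such that
$G^\circ$ is the pointwise stabilizer of $\cT(V)^{G^\circ}$.

Pass to the finite \'etale cover of $S$ corresponding to $G^\circ$. By
(H3), the space $\cT(V)^{G^\circ}$ defines there a subvariation of
$\cT(L_k)$ with constant Hodge filtration. The local monodromies at $o$
are unipotent, so they lie in $G^\circ$, and a punctured neighborhood of
$o$ lifts to the cover. By (H2), the fiber of the subvariation at $o$ is
a graded subspace of $\cT(V)$. A vector of degree $p$ in this fiber is the
value at $o$ of a flat section, and this section lies in $F^p$ because
the filtration is constant.

By Lemma \ref{rigid}, all these sections are constant and are killed by
$\beta$. Evaluating at $x_*$, we find that $\cT(V)^{G^\circ}$ is graded
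and is killed by every $\beta(v)$. The lemma follows, since $\fg$ is the
annihilator of this space.
\endproof

\begin{thm}\label{canonical}
Let $M$ be a geometric system, and let $o$ be any point of a smooth
variety $\bar S\supset S$ with simple normal crossings boundary. After
extracting roots of the boundary coordinates as in \S\ref{LimitSec}, the
system $M$ has a canonical basis at $o$. More precisely, every Hodge
basis $J$ at $o$ is canonical, and
\begin{equation}\label{trdeg}
{\rm tr.deg}\,(K_J/K)=\dim F^0\fg .
\end{equation}
\end{thm}

\proof A Hodge basis exists by Proposition \ref{lattice} and
\S\ref{LimitSec}, and it satisfies (i) and (ii). We prove (iii) and
\eqref{trdeg}.

Let $Z$ be the fundamental matrix of $dZ=\tilde AZ$ near $x_*$ with
$Z(x_*)=\tilde g(x_*)^{-1}$, and put $Y=\eps^{\bp}Z\eps^{-\bp}$. Then
$gY$ solves \eqref{epsform} and equals $1$ at $x_*$, so
\begin{equation}\label{primitive}
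gY=1+\eps\Psi+O(\eps^2),\qquad \Psi(x)=\int_{x_*}^xB .
\end{equation}
Let $K'$ be the field generated over $K$ by the coefficients of $Z$
modulo $\eps^k$. It is a Picard--Vessiot field for $L_k$. By
Proposition \ref{birkhoff} it contains $K_J$. Since $k=w+2$, formula
\eqref{orders} shows that it also contains the entries of $\Psi$.

The connection on $L_k$ is regular singular, so the differential Galois
group of $K'/K$ is $G$, by Schlesinger's density theorem (see
\cite{Katz}). An element $\sigma\in G$ commutes with $\eps$. We identify
it with its matrix over $\C[\eps]/(\eps^k)$, defined by
$\sigma u_i=\sum_j\sigma_{ij}u_j$ in $V$. It acts on $K'$ by
$Z\mapsto Z\sigma^{-1}$, that is, by
$$ Y\mapsto Y\,\eps^{\bp}\sigma^{-1}\eps^{-\bp}. $$
The choice of a lift of $\sigma$ to $\C[[\eps]]$ affects the last factor
only by $O(\eps^2)$.

The matrix $g$ is the unique solution of \eqref{MS}. Hence $\sigma$ fixes
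$K_J$ if and only if
$gY\eps^{\bp}\sigma^{-1}\eps^{-\bp}=1+O(\eps)$. By \eqref{primitive},
this is equivalent to $\eps^{\bp}\sigma\eps^{-\bp}=1+O(\eps)$, which says
that $\sigma-1$ has only components of negative degree on $V$. Thus the
Lie algebra of ${\rm Gal}(K'/K_J)$ is the part of $\fg$ of negative
degree. As $\fg$ is graded, this part is a complement of $F^0\fg$. The
Galois correspondence gives \eqref{trdeg}.

Let $v$ be a tangent vector to $S$ near $o$. By Lemma \ref{lie}, the
elements $\sigma_t=\exp(-t\beta(v))$, for $t\in\C$, belong to $G$. By
\eqref{beta},
$$ \eps^{\bp}\sigma_t^{-1}\eps^{-\bp}=1+t\,\eps B(v)+O(\eps^2). $$
So $\sigma_t$ fixes $K_J$, and \eqref{primitive} gives
\begin{equation}\label{shift}
\sigma_t(\Psi)=\Psi+tB(v).
\end{equation}

Suppose now that $\lambda$ is a linear form on $\Mat_r(\C)$ such that
$\lambda(B)$ has a primitive algebraic over $K_J$. Then $\lambda(\Psi)$
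is algebraic over $K_J$, so its orbit under the $\sigma_t$ is finite. By
\eqref{shift} this forces $\lambda(B(v))=0$. Since $v$ is arbitrary,
$\lambda(B)=0$, which is (iii).
\endproof

\begin{rem}{\rm
Unlike Theorem \ref{henn}, this result does not extend to all
subquotients. Take $U=\bG_m$, $\Lambda=\{1,x_1,x_2\}$ and $f=1$. The
system has a basis $\omega,\delta_1,\delta_2$ with $\nabla\delta_j=0$ and
$\nabla\omega=\sum_j\delta_j\,dx_j/x_j$. In the quotient by
$\delta_2-\eps\delta_1$, the logarithms of the two local monodromies at
the origin are nonzero and have ratio $\eps$. Conditions (i) and (ii)
would give $R_2=\eps R_1\neq0$ with $R_1$ and $R_2$ constant, which is
impossible.}
\end{rem}

\subsection{Sectors and intersection matrices}

We identify $K[\eps]/(\eps^k)$ with the constant variation
$\bigoplus_{j<k}\Q(j)$. By a {\em pairing of weight $n$} between Hodge
lattices we mean a map $\langle\,,\rangle:L'\times L\to K[[\eps]]$ that
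is linear in the first variable, semilinear for $\eps\mapsto-\eps$ in
the second, and induces morphisms of variations
$L'_k\otimes L_k\to(K[\eps]/(\eps^k))(-n)$.

\begin{prop}\label{functorial}
Let $J'$ and $J$ be Hodge bases of $L'$ and $L$ at $o$. A morphism of
towers $\varphi:L'\to L$ satisfies $\varphi(J'_i)=\sum_jc_{ij}J_j$ with
$c_{ij}\in\C$. A pairing of weight $n$ satisfies
$\langle J'_i,J_j\rangle\in\C\,\eps^n$.
\end{prop}

\proof For each $k$, the morphism $\varphi$ is a flat section of
$F^0\Hom(\bar L'_k,\bar L_k)$, and its value at $o$ has degree zero by
(H2). By Lemma \ref{rigid} it is constant of degree zero in the frames
$u'$ and $u$. So $\varphi(u'_i)=\sum_jc_{ij}\eps^{p_j-p'_i}u_j$ with
constants $c_{ij}$, which is the first claim.

The same argument applies to the pairing. In $(K[\eps]/(\eps^k))(-n)$
the element $\eps^m$ has degree $n-m$. Hence $\langle u'_i,u_j\rangle$ is
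a constant multiple of $\eps^{n-p'_i-p_j}$, and the second claim follows.
\endproof

Taking $\varphi$ to be the identity, we see that a Hodge basis of $L$ at
$o$ is unique up to a constant matrix. Geometric maps, such as the map
from a subsector, the projection modulo subsectors, or a symmetry, have
constant matrices in Hodge bases.

\begin{cor}\label{intersection}
Let $M$ be $M(U,\emptyset,f)$, or its odd part under an involution
preserving $f$. Suppose that the corresponding twisted cohomology with
compact supports maps bijectively onto $M$, so that there is an
intersection pairing between $M$ and its copy with $\eps$ replaced by
$-\eps$. Then the intersection matrix of a Hodge basis is $\eps^n$ times
a constant matrix. The intersection matrix of the filtered basis of
Lemma \ref{residues} is a Laurent polynomial in $\eps$.
\end{cor}

\proof The groups $H^n_c(U;\Log_k)$ are variations \cite{Sa2}, computed
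by the complexes $C(-E)/\eps^k$. As in the first paragraph of the proof
of Proposition \ref{lattice}, they define a Hodge tower. Take its odd
part if required, and let $L'$ be the quotient by torsion. Forgetting
supports gives a morphism $L'\to L$, which by hypothesis is bijective
after inverting $\eps$. It maps $F^pL'$ into $F^pL\subset M$, so $L'$ is
a second Hodge lattice in $M$. By Proposition \ref{functorial}, the
Hodge bases of $L'$ and $L$ differ by a constant matrix.

The map $a\otimes b\mapsto a(\eps)b(-\eps)$ is a morphism from
$\Log_k\otimes\Log_k$ to the constant variation. Combined with the cup
product and the trace $H^{2n}_c(U;\Q)\to\Q(-n)$, it gives a pairing of
weight $n$ between $L'$ and $L$. This is the $\eps$-expansion of the
intersection pairing, so the first statement follows from
Proposition \ref{functorial}. The second follows because $I=g^{-1}J$ and
$g^{-1}$ is a polynomial in $\eps^{-1}$.
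\endproof

\subsection{An elliptic example and remaining questions}

The construction can be followed by hand in a classical case. Let $U$ be
the curve $y^2=z(1-z)(1-xz)$ with $y\neq0$, let $f=z/((1-z)(1-xz))$, and
let $M$ be the odd part of $M(U,\emptyset,f)$. With $\theta=x\,d/dx$, the
class $\omega$ of $dz/y$ satisfies
$$ \theta^2\omega=x\,(\theta+\tfrac12+\eps)^2\,\omega . $$
The basis $I=(\eps\omega,\theta\omega)$ is filtered with levels $(1,0)$,
and its residue at $x=0$ is $\eps$ times a constant matrix. Put
$\varpi={}_2F_1(\frac12,\frac12;1;x)$. Proposition \ref{birkhoff} gives
$$ g=\begin{pmatrix}\varpi^{-1}&0\\[1mm]
-x\varpi-\eps^{-1}(1-x)\,\theta\varpi&(1-x)\varpi\end{pmatrix},\qquad
B=\begin{pmatrix}1&x^{-1}\varpi^{-2}\\[1mm]\varpi^2&1\end{pmatrix}
\frac{dx}{1-x}. $$
Here $K_J=\C(x,\varpi,\theta\varpi)$, and the letters are of the modular
type familiar from \cite{AW}. The function $\varpi$ has a logarithmic
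singularity at $x=1$, so this basis does not satisfy (ii) there. This is
why Theorem \ref{canonical} attaches a basis to each point $o$.

\smallskip

Two questions are not settled by these methods. The first is whether the
ordering of \cite{Bree1} always selects a filtered basis. A comparison
of its filtration by the number of denominators with the filtration
\eqref{FC} would be a natural way to approach this. The second concerns
the boundary values of the physical solution in a Hodge basis. As shown
in \cite{FW}, the differential equation alone does not decide whether
these have uniform weight.

\end{document}
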